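\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\title{Duality and isometries of Banach--Mazur compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\BM{\mathrm{BM}}
\newcommand\MK{\mathcal{K}}
\newcommand\MG{\mathcal{G}}
\newcommand\MI{\mathcal{I}}
\newcommand\eps{\varepsilon}

\begin{document}
\maketitle
\begin{quote}
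\noindent\textbf{Abstract}\quad
We prove that, for every $n\ge2$, the only isometries of the Banach--Mazur compactum of $n$-dimensional real normed spaces are the identity and the duality $X\mapsto X^*$. For complex spaces the isometry group is generated by duality and complex conjugation. The compactum of all convex bodies modulo affine maps has no isometry other than the identity. The same classifications hold for isometries between connected open subsets. In particular, an arbitrarily small ball around a real normed space, viewed as a pointed metric space, determines that space up to duality.
\end{quote}

\section{Introduction}\label{Sec:Intro}
The dualities of convex geometry are determined by very few of their properties. Gruber \cite{Gru92}, B\"or\"oczky and Schneider \cite{BS}, and Slomka \cite{Slo} characterized polarity, on several classes of convex sets containing the origin, by its action on the inclusion order. Artstein-Avidan and V.~Milman \cite{AM} did so for the Legendre transform. Xu, Li and Leng \cite{XLL} did so for the duality of pseudo-cones, which avoid the origin.

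These results concern sets or functions in a fixed vector space, and their proofs recover the points or rays of that space from the order. The duality of normed spaces, however, is an operation on isometry classes. On these classes the order is lost, since any unit ball has a linear image inside any other. What remains of it is the Banach--Mazur distance. We show that this remainder still determines the duality.

Let $\F$ be $\R$ or $\C$. For $n$-dimensional normed spaces $X,Y$ over $\F$, put
\[
d(X,Y)=\log\min\bigl\{\|g\|\,\|g^{-1}\| : g\colon X\to Y\text{ is a linear isomorphism}\bigr\}.
\]
The isometry classes of such spaces form a compact metric space $\BM_\F(n)$, the \textit{Banach--Mazur compactum}. Likewise, the affine classes of all convex bodies in $\R^n$ form a compact metric space $\BM_{\rm aff}(n)$ with
\[
d(K,L)=\log\min\{\lambda\ge1: K\subset gL\subset\lambda K+a,\ g\text{ an affinity},\ a\in\R^n\}.
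\]
See \cite{TJ,LS} for these spaces. The duality satisfies $d(X^*,Y^*)=d(X,Y)$, and one may ask whether any other nontrivial operation on normed spaces preserves distances. None does.

\begin{Thm}\label{Thm:Real}
Let $n\ge2$. A map $\Phi\colon\BM_\R(n)\to\BM_\R(n)$ satisfies
\[
d(\Phi(X),\Phi(Y))=d(X,Y)
\]
for all $X,Y$ if and only if either $\Phi(X)=X$ for all $X$, or $\Phi(X)=X^*$ for all $X$.
\end{Thm}

For a complex space $X$, let $\overline X$ be the complex conjugate space.

\begin{Thm}\label{Thm:Other}
Let $n\ge2$. There are exactly four distance preserving maps of $\BM_\C(n)$ into itself; they send $X$ to $X$, $X^*$, $\overline X$ and $\overline X{}^*$, respectively. The only distance preserving map of $\BM_{\rm aff}(n)$ into itself is the identity.
\end{Thm}

Write $\BM(n)$ for any one of the three compacta, and $\Gamma$ for the corresponding group of two, four or one maps listed above. A distance preserving map of a compact metric space into itself is surjective \cite[Section 1.6]{BBI}. Hence both theorems follow from the following local classification.

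\begin{Thm}\label{Thm:Local}
Let $m,n\ge2$, let $U\subset\BM(n)$ and $U'\subset\BM(m)$ be nonempty open subsets of compacta of the same kind, and let $\Phi\colon U\to U'$ be a surjective isometry. Then $m=n$ and $\Phi(X)\in\Gamma X$ for all $X\in U$. If $U$ is connected, then $\Phi$ is the restriction of a unique element of $\Gamma$.
\end{Thm}

\begin{Cor}
Let $X,Y$ be real normed spaces of finite dimensions at least $2$. There is an isometry from an open Banach--Mazur neighbourhood of $X$ onto one of $Y$ which sends $X$ to $Y$ if and only if $Y$ is isometric to $X$ or to $X^*$.
\end{Cor}

Isometries of the space of convex bodies were classified by Schneider \cite{Sch75} and by Gruber and Lettl \cite{GL} for the Hausdorff metric, and by Gruber \cite{Gru78} for the symmetric difference metric. See \cite{LM} for convex functions and \cite{CHLZ} for convex sets in Banach spaces. Artstein-Avidan, Chor and Florentin \cite{ACF} showed that the Hausdorff isometries of ball-bodies are generated by rigid motions and a duality. In none of these results does one pass to a quotient by the linear group. Khare \cite{Kha} studied norms modulo dilations, recorded Tao's remark that duality is an isometry of that space, and proposed to study its local isometries. For geodesics and equilateral sets in Banach--Mazur compacta, see \cite{AK,KS}. To our knowledge, the isometries of these compacta were not known in any dimension $n\ge2$. The closest analogues of our results are Royden's theorem on isometries of Teichm\"uller space \cite{Roy} and the triviality of the isometry group of the Gromov--Hausdorff space \cite{IT}.

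As in Royden's proof, we recover a point from the norm on a tangent space. The difficulty is that $\BM(n)$ is compact and infinite-dimensional, so it is not modelled on open sets of a Banach space and an isometry cannot simply be differentiated. We attach to a generic body $K$ a quotient $C(P_K)/V_K$ of a space of continuous functions by a finite-dimensional subspace. Using Wulff shapes, we obtain from $\Phi$ a nonlinear embedding of this space, with a nonexpansive left inverse, into an ultrapower of the corresponding space at the image point. These two maps can be linearized together. For normed spaces the result identifies $V_K$, which is the space of operators with the numerical radius as norm, and $V_K$ determines $K$ up to $\Gamma$. For general convex bodies it identifies $K$ directly.

Section \ref{Sec:Pre} contains notation and the linearization lemma. Section \ref{Sec:Gen} treats generic convex bodies and the distance near them. Theorem \ref{Thm:Local} is proved in Section \ref{Sec:Iso}.

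\section{Preliminaries and notation}\label{Sec:Pre}
Always $n\ge2$. For $x,u\in\F^n$ write $x\cdot u=\sum x_i\overline{u_i}$ and $\langle x,u\rangle=\re(x\cdot u)$. The origin is $o$, the identity is $I$, and the Euclidean unit ball is $B^n$. Unless stated otherwise, a \textit{line} or a \textit{hyperplane} in $\F^n$ is an $\F$-linear subspace of dimension $1$ or $n-1$.

A convex body is a compact convex set with nonempty interior. Its support function is $h_K(u)=\max_{x\in K}\langle x,u\rangle$. If $o\in\interior K$, its polar is $K^\circ=\{u:h_K(u)\le1\}$. A body is \textit{smooth} if each boundary point has only one outer unit normal; this holds if and only if $K^\circ$ is strictly convex. The Hausdorff metric is $\delta$. See \cite{Sch14} for basic facts on convex bodies.

We treat three cases together. In each there are groups $H\subset G$ and a space $T$ of translations:
\[
\begin{array}{c|cccc}
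 &\F&G&H&T\\ \hline
\text{(R)}&\R&\mathrm{GL}(n,\R)&\{\pm I\}&\{o\}\\
\text{(C)}&\C&\mathrm{GL}(n,\C)&\{\lambda I:|\lambda|=1\}&\{o\}\\
\text{(A)}&\R&\text{all affinities}&\{I\}&\R^n
\end{array}
\]
Cases (R) and (C) are the \textit{symmetric cases}. Let $\MK$ be the space of $H$-invariant convex bodies in $\F^n$. It is locally compact and $\sigma$-compact. We have $\BM(n)=\MK/G$ and
\[
d(K,L)=\log\min\{\lambda\ge1:K\subset gL\subset\lambda K+a,\ g\in G,\ a\in T\}.
\]
Comparing support functions shows that, for $\lambda\ge 1$,
\begin{equation}\label{eq:centre}
K\subset\lambda K+a\quad\Longleftrightarrow\quad -a\in(\lambda-1)K.
\end{equation}
The quotient map $K\mapsto[K]$ is continuous, and by \eqref{eq:centre} it is open. The group $\Gamma$ is generated by $[K]\mapsto[K^\circ]$ in case (R), and by this map and $[K]\mapsto[\overline K]$ in case (C), where the bar denotes coordinatewise conjugation.

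Let $\mathfrak g$ be the real vector space of maps $\xi(x)=Ax+b$ with $A$ linear over $\F$ and $b\in T$, equipped with the standard Euclidean norm. Then $G$ is open in $\mathfrak g$. The tangent space $\mathfrak h$ of $H$ at $I$ is $\R\, iI$ in case (C) and $\{0\}$ otherwise.

All auxiliary Banach spaces are real. For a compact Hausdorff space $Z$, the dual of $C(Z)$ is the space of signed Radon measures, and $\|\mu\|=|\mu|(Z)$.

Fix a free ultrafilter $\omega$ on $\mathbb N$. The \textit{ultrapower} of $C(P)$ is the space of bounded sequences $(f_k)$ in $C(P)$ modulo those with $\lim_\omega\|f_k\|_\infty=0$. As a Banach algebra and lattice, it is a space $C(Z)$ with $Z$ compact; see \cite{Hei}. The constant sequences embed $C(P)$ isometrically in $C(Z)$.

We need the following theorem of Koml\'os \cite{Kom}.

\begin{Lem}\label{Lem:Komlos}
Let $\rho$ be a finite positive measure. For every bounded sequence in $L^1(\rho)$ there are a subsequence and $\varphi\in L^1(\rho)$ such that the Ces\`aro means of every further subsequence converge to $\varphi$ almost everywhere.
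\end{Lem}

For a Banach space $E$, call $c\in E^*$ a \textit{tangent functional} if, for some unit vector $e$, it is the only functional with $\|c\|=c(e)=1$. In this case the norm is G\^ateaux differentiable at $e$, so
\begin{equation}\label{eq:gateaux}
\lim_{t\to+\infty}(\|te+x\|-t)=c(x)\quad\text{for all }x\in E.
\end{equation}
Let $D(E)$ be the linear span of the tangent functionals.

The next lemma combines known techniques: the use of smooth points by Figiel \cite{Fig}, smoothing as in Godefroy and Kalton \cite{GK}, and the invariant means of Lindenstrauss \cite{Lin}. Compare also \cite{HM,JMS}.

\begin{Lem}\label{Lem:Linear}
Let $E,F$ be Banach spaces with $E$ separable. Let $\psi\colon E\to F$ and $r\colon F\to E^{**}$ be $1$-Lipschitz maps with $r(\psi(x))=x$ for all $x\in E$. Then there are linear maps $S\colon E\to F$ and $\iota\colon D(E)\to F^*$ of norm at most $1$ such that $S^*\iota c=c$ for all $c\in D(E)$. In particular, $\iota$ is isometric.
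\end{Lem}

\begin{proof}
Choose $e_i\in E$ with dense span and $\sum\|e_i\|<\infty$. Let $\zeta_i$ be independent standard Gaussian variables, and put
\[
Y=\sum\zeta_ie_i,\qquad \widetilde\psi(x)=\mathbb E\,\psi(x+Y).
\]
The map $\widetilde\psi$ is $1$-Lipschitz. For $s\in\R^N$, shifting the first $N$ variables gives
\[
\widetilde\psi\Bigl(\sum_{i\le N}s_ie_i\Bigr)=\mathbb E\Bigl[\psi(Y)\exp\Bigl(\sum_{i\le N}s_i\zeta_i-\tfrac12|s|^2\Bigr)\Bigr],
\]
which is differentiable in $s$. Thus $Sx=\lim_{k\to\infty}k(\widetilde\psi(x/k)-\widetilde\psi(0))$ exists and is linear on the span of the $e_i$. By the Lipschitz bound the limit exists on all of $E$, and $\|S\|\le1$.

Let $c$ be a tangent functional at $e$. For $t>0$,
\[
r(\widetilde\psi(x))(c)+t=\bigl(r(\widetilde\psi(x))-r(\psi(-te))\bigr)(c)
\le\|\widetilde\psi(x)-\psi(-te)\|\le\mathbb E\|x+Y+te\|.
\]
By \eqref{eq:gateaux} and dominated convergence, $r(\widetilde\psi(x))(c)\le\mathbb E\,c(x+Y)=c(x)$. The same applies to $-c$. By linearity,
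\begin{equation}\label{eq:smooth}
r(\widetilde\psi(x))(c)=c(x)\quad\text{for all }x\in E,\ c\in D(E).
\end{equation}

Every abelian group has an invariant mean, that is, a positive, normalized, translation invariant linear functional on its bounded real functions. Fix such means $\mathsf M_{x\in E}$ and $\mathsf M_{z\in F}$. For $c\in D(E)$ and $y\in F$ define successively
\begin{align*}
\varphi_0(y)&=\lim\nolimits_\omega k\,r\bigl(\widetilde\psi(0)+y/k\bigr)(c),\\
\varphi_1(y)&=\mathsf M_{x\in E}\bigl(\varphi_0(y+Sx)-c(x)\bigr),\\
(\iota c)(y)&=\mathsf M_{z\in F}\bigl(\varphi_1(z+y)-\varphi_1(z)\bigr).
\end{align*}
By \eqref{eq:smooth} and the definition of $S$, the function $\varphi_0$ is finite and $\|c\|$-Lipschitz, and $\varphi_0(Sx)=c(x)$. Hence $\varphi_1$ is well defined and $\|c\|$-Lipschitz, and invariance gives $\varphi_1(y+Sx)=\varphi_1(y)+c(x)$. Therefore $\iota c$ is well defined, $|(\iota c)(y)|\le\|c\|\|y\|$, and $(\iota c)(Sx)=c(x)$. By invariance $\iota c$ is additive, and so it belongs to $F^*$. Each step is linear in $c$, which completes the proof.
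\end{proof}

\section{Generic convex bodies and the duality}\label{Sec:Gen}
We first construct a dense family of bodies without symmetries.

\begin{Lem}\label{Lem:Lines}
There are distinct lines $\ell_1,\dots,\ell_{n+3}$ in $\F^n$ such that every linear bijection permuting them is scalar and, if $\F=\C$, no conjugate-linear bijection permutes them.
\end{Lem}

\begin{proof}
Choose the lines independently and uniformly. Almost surely any $n$ of them span $\F^n$. Then a bijection $g$ of given type (linear or conjugate-linear) is determined up to a scalar by the images of $n+1$ of them.

Fix the type and a permutation $\pi$, and consider the event that some $g$ satisfies $g\ell_i=\ell_{\pi(i)}$ for all $i$. If $\pi(j)\ne j$, the conditions with $i\ne j,\pi^{-1}(j)$ determine $g$ up to a scalar without involving $\ell_j$. So the further condition $\ell_j=g^{-1}\ell_{\pi(j)}$ has probability zero. If $\pi$ is the identity, a linear $g$ is scalar. A conjugate-linear $g$ is a multiple of the conjugation in a basis determined by $\ell_1,\dots,\ell_{n+1}$, and it fixes $\ell_{n+2}$ with probability zero.
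\end{proof}

Fix such lines, and put $Q=\sum_j(\ell_j\cap B^n)$ and
\[
\MG=\{M+tQ: M\in\MK\text{ is smooth and strictly convex},\ t>0\}.
\]
The \textit{stabilizer} of $K\in\MK$ is $\{g\in G:gK=K\}$.

\begin{Lem}\label{Lem:G}
The family $\MG$ is closed under Minkowski convex combinations, and its members with stabilizer $H$ are dense in $\MK$. For $K\in\MG$, the classes $\gamma[K]$, $\gamma\in\Gamma$, are distinct.
\end{Lem}

\begin{proof}
The first claim holds because sums of smooth, strictly convex bodies are smooth and strictly convex. Such bodies are dense in $\MK$: if $o\in\interior K$, take $((K+\eta B^n)^\circ+\eta B^n)^\circ$ with small $\eta>0$. Hence $\MG$ is dense.

Let $K=M+tQ\in\MG$. Its face with outer normal $u$ is a translate of $t\sum_{\ell_j\perp u}(\ell_j\cap B^n)$. So the $\ell_j$ are exactly the lines that are translates of affine hulls of exposed faces of $K$. By Lemma \ref{Lem:Lines}, the linear part of every element of the stabilizer is scalar, necessarily of modulus one. Thus the stabilizer is $H$, except when $K$ is centrally symmetric in case (A). In that case the centrally symmetric bodies form a closed nowhere dense subset of $\MK$, and the density claim follows.

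In case (C), the same argument shows that $K$ has no conjugate-linear symmetry, so $[\overline K]\ne[K]$. In both symmetric cases $K$ is smooth and not strictly convex, whereas $K^\circ$ and $\overline K{}^\circ$ are strictly convex. This proves the last claim.
\end{proof}

Let $\MI$ be the set of $\F$-linear projections of rank one on $\F^n$. These are the maps
\[
x\otimes u\colon y\mapsto(y\cdot u)x\quad\text{with }x\cdot u=1.
\]
Equivalently, they are the matrices of trace $1$ whose $2\times2$ minors vanish. In the symmetric cases put
\[
\Sigma_K=\{p\in\MI:pK\subset K\}=\{x\otimes u:x\in\bd K,\ u\in\bd K^\circ,\ \langle x,u\rangle=1\}.
\]
Here we used that $|x\cdot u|\le1$ on $K\times K^\circ$. We have $\Sigma_{gK}=g\Sigma_Kg^{-1}$ for linear or conjugate-linear bijections $g$, and $\Sigma_{K^\circ}$ consists of the adjoints of the elements of $\Sigma_K$.

Call $K\in\MK$, and also $[K]$, \textit{generic} if
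\begin{itemize}
\item[(i)] $K$ is smooth and strictly convex;
\item[(ii)] the stabilizer of $K$ is $H$;
\item[(iii)] in the symmetric cases, every real polynomial of degree at most $2$ on the real vector space of matrices which vanishes on $\Sigma_K$ vanishes on $\MI$.
\end{itemize}
These conditions are $G$-invariant. That (i) is typical goes back to Klee \cite{Kle}.

\begin{Lem}\label{Lem:Generic}
The generic classes form a dense $G_\delta$ subset of $\BM(n)$.
\end{Lem}

\begin{proof}
For each $k$, the following subsets of $\MK$ are closed: the bodies with a boundary segment of length at least $1/k$; those with two unit normals at one point at distance at least $1/k$; and those fixed by some $g\in G$ with $\dist(g,H)\ge1/k$. For the last set, note that symmetries of a convergent sequence of bodies are uniformly bounded. Hence (i) and (ii) define $G_\delta$ sets. They are dense by Lemma \ref{Lem:G} and its proof.

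We show that (iii) defines a dense open set. Let $q_1,\dots,q_N$ be a basis of the space of restrictions to $\MI$ of real polynomials of degree at most $2$. Condition (iii) says that $\Delta=\det(q_i(x_j\otimes u_j))$ is nonzero for some $x_1\otimes u_1,\dots,x_N\otimes u_N\in\Sigma_K$.

Suppose $K_k\to K$, $x\in\bd K$, $u\in\bd K^\circ$ and $\langle x,u\rangle=1$. Let $x^k$ be the point of $K_k$ nearest to $x+u$, and let $u^k\in\bd K_k^\circ$ be a positive multiple of $x+u-x^k$. Then $x^k\otimes u^k\in\Sigma_{K_k}$ tends to $x\otimes u$. So (iii) is an open condition.

Now let $K$ satisfy (i). Choose $x_1,\dots,x_N\in\bd K$ on distinct lines, with normals $u_j\in\bd K^\circ$. Then $|x_i\cdot u_j|<1$ for $i\ne j$. The function $\Delta$ is real analytic and not identically zero on the $N$th power of the connected manifold $\{(x,u):x\cdot u=1\}$. So $\Delta\ne0$ at points $(x_j',u_j')_j$ arbitrarily close to $(x_j,u_j)_j$. Given a small $\eta>0$, put
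\[
K'=\conv\bigl((1-\eta)K\cup Hx_1'\cup\dots\cup Hx_N'\bigr).
\]
If the perturbation is small enough, then $h_{K'}(u_j')=1$, and so $x_j'\otimes u_j'\in\Sigma_{K'}$ for all $j$. Thus $K'$ satisfies (iii) and is as close to $K$ as we wish.

By Baire's theorem the generic bodies form a dense $G_\delta$ set in $\MK$. Its complement is $G$-invariant and $\sigma$-compact, so the non-generic classes form a $\sigma$-compact set. The lemma follows.
\end{proof}

From now on a generic body $K$ is always taken with $o\in\interior K$. Put $P_K=(\bd K^\circ)/H$. This is a compact metric space without isolated points, and we identify $C(P_K)$ with the $H$-invariant continuous functions on $\bd K^\circ$. For $u\in\bd K^\circ$, let $x(u)$ be the unique point of $K$ with $\langle x(u),u\rangle=1$. Define
\[
v_\xi(u)=\langle\xi(x(u)),u\rangle,\qquad V_K=\{v_\xi:\xi\in\mathfrak g\}\subset C(P_K).
\]
The space $V_K$ carries the supremum norm. In the symmetric cases, $\|v_\xi\|_\infty$ is the largest absolute value of the real part of a point in the numerical range of $\xi$.

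\begin{Lem}\label{Lem:Kernel}
If $K$ is generic, then $v_\xi=0$ if and only if $\xi\in\mathfrak h$. Hence $\dim V_K$ equals $n^2$, $2n^2-1$ and $n^2+n$ in cases (R), (C) and (A), respectively.
\end{Lem}

\begin{proof}
Clearly $v_\xi=0$ for $\xi\in\mathfrak h$. Suppose $v_\xi=0$, where $\xi(x)=Ax+b$. If $x$ is the point of $K$ nearest to $z$, then $\langle\xi(x),z-x\rangle=0$. Along a solution of $\dot z=\pm\xi(z)$ we therefore have
\[
\frac{d}{dt}\,\frac12\dist(z,K)^2=\pm\langle A(z-x),z-x\rangle\le\|A\|\dist(z,K)^2.
\]
By Gronwall's inequality the flow of $\xi$ maps $K$ onto itself. So the flow lies in $H$, and $\xi\in\mathfrak h$.
\end{proof}

The next lemma is a variant of the classical description of linear maps preserving rank one \cite{MM}. We give a proof because we need it for real-affine maps of complex matrices.

\begin{Lem}\label{Lem:Preserver}
Let $\Lambda$ be a bijection of $\MI$ such that $\Lambda$ and $\Lambda^{-1}$ are restrictions of real-affine maps. Then $\Lambda$, or $\Lambda$ followed by taking adjoints, has the form $p\mapsto gpg^{-1}$ with $g$ linear or conjugate-linear.
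\end{Lem}

\begin{proof}
Identify $p\in\MI$ with the pair $(\ell,\Pi)$ of its range and kernel, where $\ell\not\subset\Pi$. The set $\MI_\ell$ of projections with range $\ell$ and the set $\MI^\Pi$ of those with kernel $\Pi$ are affine subspaces of positive dimension. If two projections have different ranges and different kernels, then their midpoint has rank two. It follows that the $\MI_\ell$ and the $\MI^\Pi$ are exactly the maximal convex subsets of $\MI$, so $\Lambda$ permutes them. Their intersection graph is connected and bipartite, with these two families as its parts. Taking adjoints exchanges the families, so we may assume that $\Lambda$ preserves each. Then
\[
\Lambda(\ell,\Pi)=(\alpha\ell,\beta\Pi)
\]
for bijections $\alpha,\beta$ such that $\ell\subset\Pi$ if and only if $\alpha\ell\subset\beta\Pi$.

For $\Pi=u^\perp$, the map $x\mapsto x\otimes u$ identifies the affine chart $\{x:x\cdot u=1\}$ of projective space with $\MI^\Pi$. Thus, for every $\Pi$, the map $\alpha$ is a real-affine bijection from the chart of $\Pi$ onto the chart of $\beta\Pi$. In particular $\alpha$ is continuous. Fix $\Pi$, and let $A\colon\Pi\to\beta\Pi$ be the linear part of this bijection.

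If $\F=\C$, we claim that $A$ is linear or conjugate-linear. Take $x$ in the chart and $w\in\Pi\setminus\{o\}$, and choose a hyperplane $\Pi'$ containing $x+w$ but not $w$. On a complex projective line, changes of charts are M\"obius maps. So the circle $\{x+e^{i\theta}w\}$, with $x+w$ removed, is a real straight line in the chart of $\Pi'$. Its image is a real straight line in the chart of $\beta\Pi'$. Returning to the chart of $\beta\Pi$, we find that the ellipse $\{\cos\theta\,Aw+\sin\theta\,A(iw)\}$ is a circle in a complex line. Hence $A(iw)=\pm iAw$. Each sign defines a real subspace of $\Pi$, and these two subspaces cover $\Pi$. One of them is therefore $\Pi$, which proves the claim.

For either field, $\alpha$ is thus induced on one chart by a linear or conjugate-linear bijection $g$. By continuity this holds everywhere, and preservation of incidence gives $\beta\Pi=g\Pi$ for all $\Pi$.
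\end{proof}

The duality enters through the following theorem.

\begin{Thm}\label{Thm:Radius}
In the symmetric cases, let $K,L\subset\F^n$ be generic. If $V_K^*$ and $V_L^*$ are linearly isometric, then $[L]\in\Gamma[K]$.
\end{Thm}

\begin{proof}
By Lemma \ref{Lem:Kernel}, the pairing $\re\tr(\xi p)$ identifies $V_K^*$ with the matrices $p$ of real trace. Evaluation at $u$ corresponds to $x(u)\otimes u$, so the unit ball is $\conv(\Sigma_K\cup-\Sigma_K)$. For $p=x(u)\otimes u$ and $p'=x(u')\otimes u'$,
\[
|\tr(pp')|=|x(u')\cdot u|\,|x(u)\cdot u'|\le1,
\]
with equality only if $p'=p$, by (i). Hence the extreme points of the unit ball are exactly the points of $\Sigma_K\cup-\Sigma_K$. This set has the two connected components $\pm\Sigma_K$, which are separated by the trace.

After a change of sign, the given isometry $\Lambda$ therefore maps $\Sigma_K$ onto $\Sigma_L$. The function $\tr(\Lambda p)-1$ and the real and imaginary parts of the $2\times2$ minors of $\Lambda p$ vanish on $\Sigma_K$. By (iii) they vanish on $\MI$, so $\Lambda\MI\subset\MI$. Similarly $\Lambda^{-1}\MI\subset\MI$. Lemma \ref{Lem:Preserver} gives $\Sigma_{gK}=\Sigma_{L'}$, where $L'$ is $L$ or $L^\circ$.

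For a smooth body with norm $\|\cdot\|$ and $x\neq o$, the unique norm one projection onto $\F x$ is $x\otimes\nabla\log\|x\|$. So the logarithms of the norms of $gK$ and $L'$ have the same gradient on the connected set $\F^n\setminus\{o\}$. Thus $L'$ is a dilate of $gK$.
\end{proof}

It remains to compute the distance near a generic body $K$, in all three cases. For $y\in K\cap T$ put $w_y(u)=1-\langle y,u\rangle$. This is a nonnegative function in $V_K$. For $f\in C(P_K)$ define
\begin{equation}\label{eq:norm}
\|f\|_K=\min\{t\ge0:|f+v|\le tw_y\text{ for some }v\in V_K,\ y\in K\cap T\}.
\end{equation}
Since $K$ is convex, this is a seminorm. It is at most $\min_{v\in V_K}\|f+v\|_\infty$ and at least a fixed positive multiple of this quantity. In the symmetric cases the two are equal. Let $E_K$ be the separable Banach space $C(P_K)/V_K$ with the norm \eqref{eq:norm}. Its dual consists of the measures $\mu$ annihilating $V_K$, and \eqref{eq:norm} gives the dual norm
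\begin{equation}\label{eq:dual}
\|\mu\|_K^*=\max_{y\in K\cap T}\int w_y\,d|\mu|\ \ge\ \|\mu\|.
\end{equation}
Subtracting $tw_y$ and truncating, we also see that, for $v\in V_K$ and $t,\eta\ge0$,
\begin{equation}\label{eq:trunc}
-\eta\le f+v\le2tw_y+\eta\quad\Longrightarrow\quad\|f\|_K\le t+\eta.
\end{equation}
Conversely, if $t=\|f\|_K$, then the left side holds with $\eta=0$ for some $v$ and $y$.

In the rest of this section, support functions are restricted to $\bd K^\circ$, so that $h_K=1$. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $\eps\to0+$. They are uniform in $u$, and in all $f,f'\in C(P_K)$ and $\xi\in\mathfrak g$ with $\|f\|_\infty,\|f'\|_\infty,|\xi|\le R$, for any fixed $R$.

\begin{Lem}\label{Lem:Action}
If $M\in\MK$ and $h_M=1+\eps f$, then
\[
h_{(I+\eps\xi)M}=1+\eps(f+v_\xi)+o(\eps).
\]
Moreover, there is $C>0$ such that $\dist(g,H)\le C\delta(gK,K)$ whenever $g\in G$ and $\delta(gK,K)\le1/C$.
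\end{Lem}

\begin{proof}
We have $h_{(I+\eps\xi)M}(u)=\max_{z\in M}(\langle z,u\rangle+\eps\langle\xi(z),u\rangle)$. A point $z$ at which either this maximum or $h_M(u)$ is attained satisfies $z\in(1+\eps R)K$ and $\langle z,u\rangle\ge1-O(\eps)$. By strict convexity and compactness, $z=x(u)+o(1)$. This gives the expansion.

If the second claim fails, there are $g_k$ with $\delta(g_kK,K)\le 1/k$ and $s_k:=\dist(g_k,H)>k\,\delta(g_kK,K)$. The $g_k$ are bounded and all their cluster points fix $K$, so $s_k\to0$. Multiplying by elements of $H$, we may assume that $I$ is a point of $H$ nearest to $g_k$. Then $g_k=I+s_k\xi_k$ with $|\xi_k|=1$ and $\xi_k\perp\mathfrak h$. The expansion with $M=K$ gives $v_{\xi_k}\to0$, contradicting Lemma \ref{Lem:Kernel}.
\end{proof}

\begin{Thm}\label{Thm:Distance}
If $M,M'\in\MK$, $h_M=1+\eps f$ and $h_{M'}=1+\eps f'$, then
\[
d(M,M')=2\eps\|f'-f\|_K+o(\eps).
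\]
\end{Thm}

\begin{proof}
Let $t=\|f'-f\|_K$, and choose $v,y$ with $f\le f'+v\le f+2tw_y$. Then $v=O(1)$, so $v=v_\xi$ with $\xi=O(1)$. By Lemma \ref{Lem:Action}, a suitable multiple $g=(1+o(\eps))(I+\eps\xi)$ satisfies
\[
h_M\le h_{gM'}\le(1+2\eps t+o(\eps))h_M-2\eps t\langle y,\cdot\rangle.
\]
Hence $d(M,M')\le2\eps t+o(\eps)$.

For the converse, define $t$ by $e^{d(M,M')}=1+2\eps t$, so that $t=O(1)$. By \eqref{eq:centre} there are $g\in G$ and $y'\in M\cap T$ with
\[
M\subset gM'\subset(1+2\eps t)M-2\eps ty'.
\]
With $y=y'/(1+\eps R)\in K\cap T$ this gives
\[
h_M\le h_{gM'}\le h_M+2\eps tw_y+O(\eps^2).
\]
Thus $g$ is bounded and $\delta(gK,K)=O(\eps)$. By Lemma \ref{Lem:Action}, after multiplying $g$ by an element of $H$ we have $g=I+\eps\xi$ with $\xi=O(1)$, and then
\[
-o(1)\le f'-f+v_\xi\le2tw_y+o(1).
\]
By \eqref{eq:trunc}, $\|f'-f\|_K\le t+o(1)$.
\end{proof}

In general $1+\eps f$ is not a support function. We therefore use the Wulff shape
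\[
W_\eps f=\{z:\langle z,u\rangle\le1+\eps f(u)\text{ for all }u\in\bd K^\circ\},
\]
which belongs to $\MK$ when $\eps\|f\|_\infty<1$. Define $f^\eps$ by $h_{W_\eps f}=1+\eps f^\eps$. The map $f\mapsto f^\eps$ is monotone and fixes constants, so $\|f^\eps\|_\infty\le\|f\|_\infty$. It is essential that the next lemma is uniform in $f$ without any bound on its modulus of continuity.

\begin{Lem}\label{Lem:Wulff}
Uniformly for $\varphi$ in a compact subset of $C(P_K)$,
\[
(f+\varphi)^\eps=f^\eps+\varphi+o(1).
\]
Consequently $\varphi^\eps\to\varphi$ uniformly for each $\varphi$, and
\begin{equation}\label{eq:Wulff}
d(W_\eps f,W_\eps f')\le2\eps\|f'-f\|_K+o(\eps).
\end{equation}
\end{Lem}

\begin{proof}
Fix $\eta\in(0,1)$. Given $u\in\bd K^\circ$, choose $z\in W_\eps f$ with $\langle z,u\rangle=1+\eps f^\eps(u)$, and put $z'=(1+\eps(\varphi(u)-\eta))z$. We claim that $z'\in W_\eps(f+\varphi)$ for small $\eps$.

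Suppose $\langle z',u'\rangle>1+\eps(f+\varphi)(u')$ for some $u'\in\bd K^\circ$. Since $z\in(1+\eps R)K$, we get $\langle z,u'\rangle=1+O(\eps)$, and hence $h_K((u+u')/2)\ge1-O(\eps)$. As $K^\circ$ is strictly convex, $|u-u'|=o(1)$. So $\varphi(u)\le\varphi(u')+\eta/2$ for small $\eps$, and
\[
\langle z',u'\rangle=\langle z,u'\rangle+\eps(\varphi(u)-\eta)+O(\eps^2)
\le1+\eps(f+\varphi)(u')-\eps\eta/2+O(\eps^2).
\]
This is a contradiction for small $\eps$, and the claim follows.

Thus $(f+\varphi)^\eps\ge f^\eps+\varphi-\eta-O(\eps)$. Applying this to $f+\varphi$ and $-\varphi$ gives the opposite estimate. Since $\eta$ is arbitrary, the first statement is proved. Taking $f=0$ gives $\varphi^\eps\to\varphi$.

Finally, let $t=\|f'-f\|_K$ and $f\le f'+v\le f+2tw_y$. The functions $v$ and $2tw_y$ lie in a bounded subset of the finite-dimensional space $V_K$. By monotonicity and the first statement,
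\[
f^\eps-o(1)\le (f')^\eps+v\le f^\eps+2tw_y+o(1).
\]
Now \eqref{eq:Wulff} follows from \eqref{eq:trunc} and Theorem \ref{Thm:Distance}.
\end{proof}

\section{Isometries}\label{Sec:Iso}
Let $\Phi\colon U\to U'$ be as in Theorem \ref{Thm:Local}. By Lemma \ref{Lem:Generic} and Baire's theorem, the set
\[
U_0=\{X\in U:X\text{ and }\Phi(X)\text{ are generic}\}
\]
is dense in $U$. Throughout this section $K\subset\F^n$ and $L\subset\F^m$ are generic bodies with $[K]\in U_0$ and $\Phi([K])=[L]$.

Let $C(Z)$ be the ultrapower of $C(P_L)$. It contains $V_L$, so formula \eqref{eq:norm} defines a seminorm $\|\cdot\|_L$ on $C(Z)$. Passing to $\omega$-limits of $t,v,y$ in one direction, and using \eqref{eq:trunc} in the other, we obtain
\begin{equation}\label{eq:ultra}
\|(f_k)\|_L=\lim\nolimits_\omega\|f_k\|_L.
\end{equation}
Let $F=C(Z)/V_L$ with this norm. Its dual consists of the measures on $Z$ annihilating $V_L$, with the norm $\|\cdot\|_L^*$ given by \eqref{eq:dual}.

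\begin{Lem}\label{Lem:Factor}
There are $1$-Lipschitz maps $\psi\colon E_K\to F$ and $r\colon F\to E_K^{**}$ with $r(\psi(f))=f$ for all $f\in E_K$.
\end{Lem}

\begin{proof}
In each class $X\in\BM(n)$ choose a body $M_X$ with $K\subset M_X\subset\lambda K+a$, where $\log\lambda=d([K],X)$ and $a\in T$. By \eqref{eq:centre} and the boundedness of $d$, we have $\|h_{M_X}-1\|_\infty\le C\,d([K],X)$ on $\bd K^\circ$, with $C$ depending only on $K$. Put
\[
\Log^K_\eps X=(h_{M_X}-1)/\eps\in C(P_K),\qquad \Exp^K_\eps f=[W_\eps f].
\]
Thus $\Log_\eps^K$ sends classes at distance $O(\eps)$ from $[K]$ to uniformly bounded functions, and $\Exp_\eps^K$ does the converse. For such classes and functions, Theorem \ref{Thm:Distance} and Lemma \ref{Lem:Wulff} give
\begin{equation}\label{eq:LogExp}
\begin{aligned}
\|\Log^K_\eps X-\Log^K_\eps X'\|_K&=d(X,X')/(2\eps)+o(1),\\
d(\Exp^K_\eps f,\Exp^K_\eps f')/(2\eps)&\le\|f-f'\|_K+o(1).
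\end{aligned}
\end{equation}
Moreover,
\begin{equation}\label{eq:inverse}
\Exp^K_\eps\Log^K_\eps X=X,\qquad \|\Log^K_\eps\Exp^K_\eps f-f\|_K\to0\quad\text{for each fixed }f.
\end{equation}
The first relation holds since a body is the Wulff shape of its support function. For the second, apply Theorem \ref{Thm:Distance} to $W_\eps f$ and the chosen representative of its class. This gives $\|\Log^K_\eps\Exp^K_\eps f-f^\eps\|_K\to0$, and we know that $f^\eps\to f$.

Make the same construction at $L$. For $f\in C(P_K)$ and a bounded sequence $(f_k)$ in $C(P_L)$, define
\begin{align*}
\psi(f)&=\bigl(\Log^L_{1/k}\Phi(\Exp^K_{1/k}f)\bigr)_k,\\
r((f_k))&=\lim\nolimits_\omega\Log^K_{1/k}\Phi^{-1}(\Exp^L_{1/k}f_k),
\end{align*}
the limit being taken in the weak$^*$ topology of $E_K^{**}$. Since $U$ and $U'$ are open, the terms are defined for large $k$, and they are bounded. By \eqref{eq:ultra} and \eqref{eq:LogExp} both maps are $1$-Lipschitz for the seminorms, so they pass to $E_K$ and $F$. Finally, \eqref{eq:inverse}, applied first at $L$ and then at $K$, gives $r(\psi(f))=f$.
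\end{proof}

Let $D$ be the space of finitely supported measures on $P_K$ annihilating $V_K$. Any $1+\dim V_K$ points support a nonzero element of $D$. Since $P_K$ has no isolated points,
\begin{equation}\label{eq:small}
\begin{gathered}
\text{every nonempty open subset of $P_K$, with any finite set removed,}\\
\text{contains the support of some $c\in D$ with $\|c\|=1$.}
\end{gathered}
\end{equation}

\begin{Lem}\label{Lem:Iota}
There are linear maps $\iota\colon D\to F^*$ and $S^*\colon F^*\to E_K^*$ such that $\|S^*\|\le1$ and
\[
\|\iota c\|_L^*=\|c\|_K^*,\qquad S^*\iota c=c\qquad\text{for all }c\in D.
\]
\end{Lem}

\begin{proof}
By Lemmas \ref{Lem:Linear} and \ref{Lem:Factor}, it suffices to show that $D\subset D(E_K)$. Call $c\in D$ \textit{balanced} if $\int\langle a,u\rangle\,d|c|(u)=0$ for all $a\in T$. By \eqref{eq:dual} and $o\in\interior K$, this is equivalent to $\|c\|_K^*=\|c\|$.

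\medskip
\noindent\textit{Assertion I.} Every balanced $c$ belongs to $D(E_K)$.
\medskip

The balanced measures of the form $\varphi c$ with $\varphi\ge0$ form a pointed polyhedral cone containing $c$. It is generated by its extreme rays. Let $c'$ span such a ray, with $\|c'\|=1$. Every element of the cone supported in $\supp c'$ is a multiple of $c'$.

Choose $e\in C(P_K)$ equal to the sign of $c'$ on $\supp c'$, with $|e|<1$ elsewhere. Then $\|e\|_K=c'(e)=\|c'\|_K^*=1$. Suppose $\mu\in E_K^*$ and $\mu(e)=\|\mu\|_K^*=1$. Since $\|\mu\|\le1$, the measure $\mu$ is supported in $\supp c'$, has the signs of $c'$, and satisfies $\|\mu\|=1$. So it is balanced and lies in the cone, whence $\mu=c'$. Thus $c'$ is a tangent functional, which proves Assertion I.

\medskip
\noindent\textit{Assertion II.} The balanced measures span $D$.
\medskip

In the symmetric cases every $c\in D$ is balanced. In case (A), let $c\in D$. By \eqref{eq:small}, choose $c_0,\dots,c_n\in D$ with supports disjoint from each other and from $\supp c$, such that $o$ is interior to the convex hull of the vectors $\int u\,d|c_i|$. There are $t_i\ge0$ with $\sum t_i\int u\,d|c_i|=-\int u\,d|c|$. The two measures $c\pm\sum t_ic_i$ are balanced, and $c$ is their average.
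\end{proof}

\subsection{Isometries for normed spaces}
In the symmetric cases, $\|\cdot\|_K^*$ and $\|\cdot\|_L^*$ are total variation norms. Assertion I below is an elementary instance of the extension of isometries defined on subspaces of $L^1$; see Rudin \cite{Rud} and Hardin \cite{Har}. Results of that kind were applied to Teichm\"uller spaces by Markovic \cite{Mar}.

\begin{Lem}\label{Lem:Sym}
In the symmetric cases, $m=n$ and $[L]\in\Gamma[K]$.
\end{Lem}

\begin{proof}
Fix $N\ge3$. Choose pairwise disjoint finite sets $J_1,\dots,J_N\subset P_K$ such that
\[
\max_{J_a}|v|\ge(1-1/N)\|v\|_\infty\quad\text{for all }v\in V_K\text{ and all }a.
\]
Let $J$ be their union, and identify measures on $J$ with vectors $b=(b_j)_{j\in J}$. We say that a measure \textit{represents} $\sigma\in V_K^*$ if its restriction to $V_K$ is $\sigma$. By the Hahn--Banach theorem, every $\sigma$ is represented on each $J_a$ by a measure of norm at most $\|\sigma\|/(1-1/N)$.

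Let $D_J$ be the space of $c\in D$ supported in $J$. For distinct $j,j'\in J$, some $J_a$ contains neither. Representing evaluation at $j$ on this $J_a$, we obtain $c\in D_J$ with $c_j=1$ and $c_{j'}=0$. So the sets $\{c_j=0\}$ are distinct hyperplanes of $D_J$.

\medskip
\noindent\textit{Assertion I.} There are measures $\nu_j$ on $Z$ with $\|\nu_j\|=1$ and $\iota c=\sum_jc_j\nu_j$ for all $c\in D_J$.
\medskip

Choose a finite positive Radon measure $\rho$ with respect to which all elements of $\iota D_J$ have densities. Using a basis of $D_J$, write the density of $\iota c$ at $z$ as $\varphi_z(c)$, with $\varphi_z\in D_J^*$. Then
\[
\int|\varphi_z(c)|\,d\rho(z)=\sum_j|c_j|.
\]
The right side is additive on each open chamber cut out by the hyperplanes $\{c_j=0\}$. So for $c,c'$ in the same chamber, $\varphi_z(c)\varphi_z(c')\ge0$ almost everywhere. Using a countable dense set of pairs, we see that for almost every $z$ the functional $\varphi_z$ changes sign on no chamber. If such a $\varphi_z$ is nonzero, its kernel is covered by the hyperplanes, so $\varphi_z$ is a multiple of exactly one coordinate $c_j$.

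Partitioning $Z$ accordingly gives $\iota c=\sum c_j\nu_j$ with mutually singular $\nu_j$. Hence $\sum_j(\|\nu_j\|-1)|c_j|=0$ on $D_J$. Near a point lying only on the $j$th hyperplane, all terms except possibly the $j$th are differentiable. Thus $\|\nu_j\|=1$, which proves Assertion I.

\medskip
For $\sigma\in V_K^*$, represented by $b$ on $J$, let $\Lambda_N\sigma$ be the restriction of $\sum b_j\nu_j$ to $V_L$. This is independent of $b$, since $\iota D_J$ annihilates $V_L$. So $\Lambda_N\colon V_K^*\to V_L^*$ is linear, and
\begin{equation}\label{eq:upper}
\|\Lambda_N\sigma\|\le\|\sigma\|/(1-1/N).
\end{equation}

\medskip
\noindent\textit{Assertion II.} $\|\Lambda_N\sigma\|\ge(1-2/N)\|\sigma\|$.
\medskip

Extend $\Lambda_N\sigma$ to a measure $\mu$ on $Z$ of the same norm. If $b$ represents $\sigma$ on $J$, then $\mu-\sum b_j\nu_j\in F^*$. Define a measure on $P_K$ by
\[
\kappa=b+S^*\Bigl(\mu-\sum b_j\nu_j\Bigr).
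\]
It represents $\sigma$. Since $S^*\iota c=c$ on $D_J$, it does not depend on $b$. Choose $a$ with $|\kappa|(J_a)\le\|\kappa\|/N$, and then take $b$ supported in $J_a$. We obtain
\[
\|\kappa\|+\|b\|-2|\kappa|(J_a)\le\|\kappa-b\|\le\|\mu\|+\|b\|.
\]
Hence $(1-2/N)\|\sigma\|\le(1-2/N)\|\kappa\|\le\|\mu\|$, which proves Assertion II.

\medskip
By \eqref{eq:upper} and Assertion II, a subsequence of $(\Lambda_N)$ converges to a linear isometric embedding of $V_K^*$ into $V_L^*$. The same argument applies to $\Phi^{-1}$. So the two spaces have equal dimensions and are isometric. Lemma \ref{Lem:Kernel} gives $m=n$, and Theorem \ref{Thm:Radius} gives $[L]\in\Gamma[K]$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{Thm:Local} in the symmetric cases.}]
By Lemma \ref{Lem:Sym}, $m=n$ and $\Phi(X)\in\Gamma X$ for $X\in U_0$. Since $\Gamma$ is finite and $U_0$ is dense, this holds for all $X\in U$.

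Given $X\in U$, choose an open Hausdorff ball $\mathcal B\subset\MK$ around a representative of $X$ whose image lies in $U$. By Lemma \ref{Lem:G}, the set $\mathcal B\cap\MG$ is dense in $\mathcal B$. It is closed under Minkowski convex combinations and hence connected. By the same lemma, the finitely many relatively closed sets
\[
\{M\in\mathcal B\cap\MG:\Phi([M])=\gamma[M]\},\qquad\gamma\in\Gamma,
\]
are pairwise disjoint. They cover $\mathcal B\cap\MG$, so one of them is the whole set. By continuity, $\Phi$ agrees with a single $\gamma$ on the image of $\mathcal B$, which is a neighbourhood of $X$.

Again by Lemma \ref{Lem:G}, distinct elements of $\Gamma$ do not agree on any nonempty open set. So $\gamma$ is unique and depends on $X$ in a locally constant way. If $U$ is connected, it is constant.
\end{proof}

\subsection{Isometries for general convex bodies}
In case (A) the body itself appears in the dual norm \eqref{eq:dual}, and the embedding $\iota$ is enough to recover it.

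\begin{Lem}\label{Lem:Aff}
In case (A), $m=n$ and $[L]=[K]$.
\end{Lem}

\begin{proof}
Choose $u_0,\dots,u_n\in\bd K^\circ$ with $o$ in the interior of their convex hull. By \eqref{eq:small} there are $c_{i,a}\in D$, for $0\le i\le n$ and $a\ge1$, with pairwise disjoint supports, such that $\|c_{i,a}\|=1$ and $\supp c_{i,a}$ lies within $1/a$ of $u_i$. By Lemma \ref{Lem:Iota} and \eqref{eq:dual}, the measures $\iota c_{i,a}$ have bounded total variations. They all have densities with respect to one finite positive measure $\rho$ on $Z$.

For each $i$, pass to a subsequence as in Lemma \ref{Lem:Komlos} and renumber it. Put
\[
b_{i,k}=\frac1{2k}\sum_{a=1}^{2k}(-1)^ac_{i,a},\qquad \iota b_{i,k}=\varphi_{i,k}\,\rho.
\]
As $k\to\infty$, the measures $|b_{i,k}|$ converge weakly to the unit mass at $u_i$. Also $\varphi_{i,k}\to0$ almost everywhere, since the even and odd subsequences have the same Ces\`aro limit. For fixed $\varphi\in L^1(\rho)$ and $t\ge0$, dominated convergence with majorant $2|\varphi|$ gives
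\begin{equation}\label{eq:split}
|\varphi+t\varphi_{i,k}|-|\varphi|-t|\varphi_{i,k}|\longrightarrow0\quad\text{in }L^1(\rho).
\end{equation}
The functions $y\mapsto\int w_y|\varphi_{i,k}|\,d\rho$ are affine and uniformly bounded on $L$. Restricting $k$ to a subsequence, we may assume that they converge uniformly on $L$ to affine functions $\beta_i\colon\R^m\to\R$.

Let $t_0,\dots,t_n\ge0$. The measures $b_{i,k_i}$ with different $i$ have disjoint supports. Since $\iota$ is isometric,
\[
\max_{x\in K}\sum_it_i\int w_x\,d|b_{i,k_i}|
=\max_{y\in L}\int w_y\Bigl|\sum_it_i\varphi_{i,k_i}\Bigr|\,d\rho.
\]
Let $k_n\to\infty$, then $k_{n-1}\to\infty$, and so on. By \eqref{eq:split} and the uniform boundedness of the $w_y$,
\begin{equation}\label{eq:support}
\max_{x\in K}\sum_it_i(1-\langle x,u_i\rangle)=\max_{y\in L}\sum_it_i\beta_i(y).
\end{equation}

Define affine maps into $\R^{n+1}$ by $\alpha(x)=(1-\langle x,u_i\rangle)_i$ and $\beta(y)=(\beta_i(y))_i$. By \eqref{eq:support}, the closed convex sets $\alpha(K)-\R_+^{n+1}$ and $\beta(L)-\R_+^{n+1}$ have the same support function, so they are equal. Write $\sum\theta_iu_i=o$ with $\theta_i>0$ and $\sum\theta_i=1$. Then $\alpha$ is a bijection onto the affine hyperplane $\Pi=\{s:\sum\theta_is_i=1\}$. No two distinct points of $\Pi$ are comparable in the coordinatewise order.

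If $s\in\alpha(K)$, then $s\le s'\le s''$ for some $s'\in\beta(L)$ and $s''\in\alpha(K)$. So $s=s'=s''$. Hence $\alpha(K)\subset\beta(L)$, and $m\ge n$. The same argument for $\Phi^{-1}$ gives $m=n$. Now $\beta(L)$ has dimension at most $n$ and contains the $n$-dimensional set $\alpha(K)$. Therefore $\beta$ is also a bijection onto $\Pi$. Each point of $\beta(L)$ lies below a point of $\alpha(K)$, and so equals it. Thus $K=\alpha^{-1}\beta(L)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{Thm:Local} in case (A).}]
By Lemma \ref{Lem:Aff}, $m=n$ and $\Phi$ is the identity on the dense set $U_0$. By continuity it is the identity on $U$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AK} A.~Arias and V.~Kovalchuk, A remark on geodesics in the Banach Mazur distance, arXiv:2210.16384.
\bibitem{ACF} S.~Artstein-Avidan, A.~Chor and D.~Florentin, A full classification of the isometries of the class of ball-bodies, arXiv:2503.02613.
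\bibitem{AM} S.~Artstein-Avidan and V.~Milman, The concept of duality in convex analysis, and the characterization of the Legendre transform, Ann. of Math. 169 (2009), 661--674.
\bibitem{BS} K.~J.~B\"or\"oczky and R.~Schneider, A characterization of the duality mapping for convex bodies, Geom. Funct. Anal. 18 (2008), 657--667.
\bibitem{BBI} D.~Burago, Yu.~Burago and S.~Ivanov, A Course in Metric Geometry, Amer. Math. Soc., 2001.
\bibitem{CHLZ} L.~Cheng, W.~He, C.~Liu and Z.~Zheng, Surjective Hausdorff isometries of hyperspaces of bounded closed convex sets, arXiv:2609.18252.
\bibitem{Fig} T.~Figiel, On nonlinear isometric embeddings of normed linear spaces, Bull. Acad. Polon. Sci. 16 (1968), 185--188.
\bibitem{GK} G.~Godefroy and N.~J.~Kalton, Lipschitz-free Banach spaces, Studia Math. 159 (2003), 121--141.
\bibitem{Gru78} P.~M.~Gruber, Isometries of the space of convex bodies of $E^d$, Mathematika 25 (1978), 270--278.
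\bibitem{Gru92} P.~M.~Gruber, The endomorphisms of the lattice of norms in finite dimensions, Abh. Math. Sem. Univ. Hamburg 62 (1992), 179--189.
\bibitem{GL} P.~M.~Gruber and G.~Lettl, Isometries of the space of convex bodies in Euclidean space, Bull. London Math. Soc. 12 (1980), 455--462.
\bibitem{Har} C.~D.~Hardin, Isometries on subspaces of $L^p$, Indiana Univ. Math. J. 30 (1981), 449--465.
\bibitem{Hei} S.~Heinrich, Ultraproducts in Banach space theory, J. Reine Angew. Math. 313 (1980), 72--104.
\bibitem{HM} S.~Heinrich and P.~Mankiewicz, Applications of ultrapowers to the uniform and Lipschitz classification of Banach spaces, Studia Math. 73 (1982), 225--251.
\bibitem{IT} A.~O.~Ivanov and A.~A.~Tuzhilin, Isometry group of Gromov--Hausdorff space, Mat. Vesnik 71 (2019), 123--154.
\bibitem{JMS} W.~B.~Johnson, B.~Maurey and G.~Schechtman, Non-linear factorization of linear operators, Bull. London Math. Soc. 41 (2009), 663--668.
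\bibitem{Kha} A.~Khare, The non-compact normed space of norms on a finite-dimensional Banach space, arXiv:1810.06188.
\bibitem{Kle} V.~Klee, Some new results on smoothness and rotundity in normed linear spaces, Math. Ann. 139 (1959), 51--63.
\bibitem{KS} T.~Kobos and K.~Swanepoel, Equilateral dimension of the planar Banach--Mazur compactum, Proc. Amer. Math. Soc.; LSE Research Online, eprint 127888.
\bibitem{Kom} J.~Koml\'os, A generalization of a problem of Steinhaus, Acta Math. Acad. Sci. Hungar. 18 (1967), 217--229.
\bibitem{LS} M.~Lassak and S.~J.~Szarek, Banach--Mazur distance and related methods of comparing convex bodies, arXiv:2611.21947.
\bibitem{LM} B.~Li and F.~Mussnig, Metrics and isometries for convex functions, arXiv:2010.12846.
\bibitem{Lin} J.~Lindenstrauss, On nonlinear projections in Banach spaces, Michigan Math. J. 11 (1964), 263--287.
\bibitem{MM} M.~Marcus and B.~N.~Moyls, Transformations on tensor product spaces, Pacific J. Math. 9 (1959), 1215--1221.
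\bibitem{Mar} V.~Markovic, Biholomorphic maps between Teichm\"uller spaces, Duke Math. J. 120 (2003), 405--431.
\bibitem{Roy} H.~L.~Royden, Automorphisms and isometries of Teichm\"uller space, in: Advances in the Theory of Riemann Surfaces, Ann. of Math. Studies 66 (1971), 369--383.
\bibitem{Rud} W.~Rudin, $L^p$-isometries and equimeasurability, Indiana Univ. Math. J. 25 (1976), 215--228.
\bibitem{Sch75} R.~Schneider, Isometrien des Raumes der konvexen K\"orper, Colloq. Math. 33 (1975), 219--224.
\bibitem{Sch14} R.~Schneider, Convex Bodies: The Brunn--Minkowski Theory, 2nd ed., Cambridge Univ. Press, 2014.
\bibitem{Slo} B.~A.~Slomka, On duality and endomorphisms of lattices of closed convex sets, Adv. Geom. 11 (2011), 225--239.
\bibitem{TJ} N.~Tomczak-Jaegermann, Banach--Mazur Distances and Finite-Dimensional Operator Ideals, Longman, 1989.
\bibitem{XLL} Y.~Xu, J.~Li and G.~Leng, Dualities and endomorphisms of pseudo-cones, arXiv:2203.09666.
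\end{thebibliography}

\end{document}
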